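\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ev}{\operatorname{ev}}

\title{On Roth's theorem for spiraling geodesics\\ and shrinking targets in arithmetic homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the trajectory of an algebraic point under a diagonal flow, in an arithmetic quotient of a linear algebraic group. We prove a Roth-type theorem: the trajectory does not approach a flow-invariant algebraic target exponentially fast, unless it is asymptotic to a closed homogeneous orbit contained in the target. We also prove a Mordell--Lang-type theorem and a gcd bound for the lattice elements met along the trajectory. In negative curvature, this bounds the spiraling of every algebraic geodesic ray and its approach to algebraic points. In Diophantine approximation, it gives the size of every polynomial in two consecutive convergents of an algebraic number, and the Zariski density of every infinite set of Dirichlet approximations to a totally irrational algebraic vector.
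\footnote{{\bf Keywords:} geodesic flow, spiraling, shrinking target, arithmetic group, Roth theorem, Subspace Theorem, continued fraction. {\bf AMS codes:} 11J87, 37A17, 11J70, 22E40, 53C22.}
\end{abstract}

\section{Introduction}

Let $X$ be a Riemannian symmetric space with sectional curvature at most $-1$, and let $M=\Ga\backslash X$ be a compact arithmetic manifold. By this we mean that there are a connected semisimple $\QQ$-group $G$ and a surjective morphism $G(\RR)^\circ\to{\rm Isom}(X)^\circ$ with compact kernel, and that $\Ga$ is a torsion free subgroup of $G(\QQ)\cap G(\RR)^\circ$ commensurable with $G(\ZZ)$. Let $k$ be the field of real algebraic numbers. A point of $X\cup\partial_\infty X$ is {\it algebraic} if the Lie algebra of its stabilizer is defined over $k$. When $M$ comes from a quadratic form over a number field, this says that the point has algebraic coordinates in the projective model. A geodesic ray is {\it algebraic} if its point at infinity is. We use the same words in $M$.

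Hersonsky and Paulin \cite{HP} estimated how long almost every geodesic ray follows a totally geodesic submanifold, and how near it comes to a point. Their results are analogues of Khintchine's theorem, and give no information on a specified ray. Our aim is to prove the matching analogues of Roth's theorem, which hold for every algebraic ray.

Let $C$ be a compact connected embedded totally geodesic submanifold of $M$, with $0<\dim C<\dim M$, and fix a small tubular neighborhood of $C$. For a geodesic ray $\rho$, let $\mathfrak p(\rho,t)$ be the length of the longest time interval containing $t$ that $\rho$ spends in this neighborhood, or $0$ if there is none. By \cite{HP}, the upper limit of $\mathfrak p(\rho,t)/\log t$ is almost surely a positive constant.

\begin{theo}\label{spiral}
If $\rho$ is an algebraic geodesic ray in $M$, then either $d(\rho(t),C)$ tends to $0$, or
$$\lim_{t\to+\infty}\frac{\mathfrak p(\rho,t)}{t}=0\;.$$
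\end{theo}

\begin{theo}\label{points}
Let $\rho$ be an algebraic geodesic ray and $x_0$ an algebraic point in $M$. Unless $\rho$ is asymptotic to a closed geodesic through $x_0$, for every $\epsilon>0$ we have $d(\rho(t),x_0)\geq e^{-\epsilon t}$ when $t$ is large enough.
\end{theo}

In the next statement the target is a second algebraic ray, which may be the first one.

\begin{theo}\label{fellow}
Let $\rho,\rho'$ be geodesic rays in $X$ with algebraic points at infinity $\xi,\xi'$, and let $r,\epsilon>0$. For $t$ large enough, if $0\leq s\leq t$ and $\delta\in\Ga$ satisfy $d(\delta\rho'(s+\tau),\rho(t+\tau))\leq r$ for all $\tau\in[0,\epsilon t]$, then $\delta\xi'=\xi$.
\end{theo}

These statements are instances of one which requires neither compactness nor negative curvature. Now let $G$ be any connected $\QQ$-subgroup of $\SL_N$, and $\Ga$ a subgroup of $G(\QQ)$ commensurable with $G(\ZZ)$. An {\it algebraic flow} is a one-parameter subgroup $(a_t)$ of $G(\RR)$ which is diagonal in a basis of $\RR^N$ with coordinates in $k$. An {\it algebraic target} is the common zero set in $G(\RR)$ of polynomials with coefficients in $k$. Distances in $G(\RR)$ are measured with a matrix norm. Since trajectories do cross transverse hypersurfaces, we take targets saturated by the flow.

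\begin{theo}\label{targets}
Let $(a_t)$ be an algebraic flow, $x\in G(k)$, and $Z$ an algebraic target with $Za_t=Z$ for all $t$. Then at least one of the following holds.
\begin{enumerate}
\item[(1)] For every compact set $\Omega\subset G(\RR)$ and every $\epsilon>0$, if $t$ is large enough, then
$$d(\ga xa_t,Z)\geq e^{-\epsilon t}\qquad\text{for every $\ga\in\Ga$ such that $\ga xa_t\in\Omega$}\;.$$
\item[(2)] There are a connected $\QQ$-subgroup $H'$ of $G$ without non trivial $\QQ$-character and $y\in G(\RR)$, such that $H'(\RR)y$ is flow-invariant and contained in $Z$, and the trajectories $\Ga xa_t$ and $\Ga ya_t$ are asymptotic as $t\to+\infty$.
\end{enumerate}
\end{theo}

In the second case, $H'(\RR)y$ projects to a closed orbit of finite volume in $\Ga\backslash G(\RR)$. The same subgroups govern the algebraic relations satisfied by the elements of $\Ga$ met along the trajectory.

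\begin{theo}\label{ML}
Let $(a_t)$ be an algebraic flow, $x\in G(k)$, and $\Omega\subset G(\RR)$ a compact set. Assume that
$$R=\{\ga\in\Ga\;:\;\ga xa_t\in\Omega\ \text{for some}\ t\geq0\}$$
is infinite. There is a connected $\QQ$-subgroup $H$ of $G$, depending only on $x$ and $(a_t)$, such that $R$ lies in finitely many cosets $\ga H$, and every infinite subset of $R\cap\ga H$ is Zariski dense in $\ga H$.
\end{theo}

We give two arithmetic applications. Let $p_n/q_n$ be the convergents of an irrational real number $\xi$. When $n$ has a fixed parity, the points $z_n=(p_n,q_n,p_{n-1},q_{n-1})$ lie on the affine quadric $\mathcal Q$ with equation $x_1x_4-x_2x_3=(-1)^{n-1}$.

\begin{theo}\label{CF}
Assume that $\xi$ is algebraic of degree at least $3$. Let $P,P'\in\ZZ[x_1,\dots,x_4]$, and let $n$ tend to $+\infty$ with a fixed parity.
\begin{enumerate}
\item[(1)] If $P$ is not constant on $\mathcal Q$, then $|P(z_n)|=q_n^{\lambda+o(1)}$ for some integer $\lambda\geq1$, and $|P(z_n)|_p=q_n^{o(1)}$ for every prime $p$. Thus $P(z_n)$ vanishes finitely often, and its greatest prime factor tends to infinity.
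\item[(2)] If the common complex zeros of $P$ and $P'$ have codimension at least $2$ in $\mathcal Q$, then $\gcd(P(z_n),P'(z_n))=q_n^{o(1)}$.
\item[(3)] We have $\max_{0\leq m<n}\gcd(q_m,q_n)=q_n^{o(1)}$.
\end{enumerate}
\end{theo}

By Dirichlet's theorem, an irrational $\alpha\in\RR^d$ has infinitely many rational approximations with $\|\alpha-p/q\|_\infty\leq q^{-1-1/d}$. For algebraic $\alpha$ lying in no rational affine hyperplane, no hypersurface contains infinitely many of them, even if it passes through $\alpha$.

\begin{theo}\label{simult}
Let $\alpha\in k^d$, with $1,\alpha_1,\dots,\alpha_d$ linearly independent over $\QQ$, and let $F$ be a non zero integer polynomial in $d$ variables. There exists $\eta>0$ such that only finitely many $(p,q)\in\ZZ^d\times\ZZ_{>0}$ satisfy
$$F(p/q)=0\qquad\text{and}\qquad\|\alpha-p/q\|_\infty\leq q^{-1-\frac1d+\eta}\;.$$
\end{theo}

Our main result is Theorem \ref{main}. It concerns any sequence in an $S$-arithmetic group which stays at sublinear distance from an algebraic flat, and it gives the exact exponential size of any polynomial along that sequence. In Section \ref{sec:env}, we attach to a direction in such a flat a $\QQ$-subgroup, its envelope. In Section \ref{sec:sub}, we show that a minimal exceptional subspace in the Subspace Theorem is invariant under the envelope, whatever the representation. This replaces the case by case study of exceptional subspaces, and yields the main result. The remaining sections contain the applications.

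The results are ineffective. They do not give the bound $O(\log t)$ that the almost sure laws suggest, and they do not apply to the spiraling around Zariski dense convex-cocompact subgroups considered in \cite{HP}.

Almost sure laws for cusp excursions are due to Sullivan \cite{Sul} and Kleinbock--Margulis \cite{KM}. The cusp excursions of algebraic points are described by the theorems of Roth and Schmidt: see Faltings--W\"ustholz \cite{FW}, Breuillard--de Saxc\'e \cite{BS} and de Saxc\'e \cite{Sax}. Those statements are empty on a compact quotient. Inside the space, the closest results known to us concern repetitions. Following \cite{AB}, Bugeaud \cite{Bug} excluded long repeated or mirrored blocks from the continued fractions of non quadratic algebraic numbers, and the preprint \cite{Tr} treats long repetitions on arithmetic surfaces. Theorem \ref{fellow} is a version of the results on repeated blocks in all dimensions. For a binary form in $p_n,q_n$, the estimates in Theorem \ref{CF} (1) go back to Roth and Ridout; see \cite{BN} for other properties of convergents. Approximation on a given subvariety was studied through Chow weights in \cite{EF}. When $G$ is a split torus, the theorems of Section \ref{sec:sub} are forms of the results on $S$-units of Evertse \cite{Eve}, Laurent \cite{Lau}, Corvaja--Zannier \cite{CZ} and Levin \cite{Lev}.

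\section{On algebraic flats and their rational envelopes}\label{sec:env}

Let $S$ be a finite set of places of $\QQ$ containing $\infty$, and $\ZZ_S$ the ring of $S$-integers. For $v\in S$, let $k_v$ be the field of elements of $\QQ_v$ that are algebraic over $\QQ$. Let $G$ be a connected $\QQ$-subgroup of $\SL_N$, with Lie algebra $\mathfrak g$. Let $\Ga$ be a subgroup of $G(\QQ)$ commensurable with $G(\ZZ_S)$, embedded diagonally in $\prod_{v\in S}G(\QQ_v)$.

A {\it representation} is a finite dimensional $\QQ$-vector space $W$ with an algebraic linear action of $G$ defined over $\QQ$. We fix norms $\|\cdot\|_v$ on the spaces $W\otimes\QQ_v$. A {\it lattice} is a finitely generated $\ZZ_S$-submodule. Every $\Ga$-orbit in $W$ lies in a lattice. By the product formula, $\prod_{v\in S}\|w\|_v$ is bounded away from $0$ on the non zero vectors of a lattice.

For each $v\in S$, let $T_v$ be a torus of $G$, defined and split over $k_v$, possibly trivial. We call $A=\prod_v T_v(\QQ_v)$ an {\it algebraic flat}. A {\it direction} is a family $Y=(Y_v)$, where $Y_v$ is a morphism from the character group of $T_v$ to $\RR$. Given positive numbers $t_n\to+\infty$, a sequence of numbers, vectors or matrices is {\it subexponential} if its norm is at most $e^{o(t_n)}$ at every $v\in S$. A {\it tracking sequence} with direction $Y$ is a sequence $(\ga_n,a_n,t_n)$, with $\ga_n\in\Ga$, $a_n\in A$ and $t_n\to+\infty$, such that
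\begin{itemize}
\item $\log|\chi(a_n)|_v=Y_v(\chi)\,t_n+o(t_n)$ for every $v\in S$ and every character $\chi$ of $T_v$;
\item the sequence $(\ga_na_n)$ is subexponential.
\end{itemize}
As $G\subset\SL_N$, the images of $(\ga_na_n)^{\pm1}$ in any representation are then subexponential.

\medskip\noindent{\bf Examples.}

(1) Let $S=\{\infty\}$ and let $(a_t)$ be an algebraic flow. Its Zariski closure $T$ is a torus defined and split over $k$, and $\chi(a_t)=e^{Y(\chi)t}$ defines a direction. If $t_n\to+\infty$ and $\ga_na_{t_n}$ is bounded, then $(\ga_n,a_{t_n},t_n)$ is a tracking sequence.

(2) Let $\xi\in k-\QQ$. Let $a_t\in\SL_2(\RR)$ multiply the column vectors $(\xi,1)$ and $(1,0)$ by $e^t$ and $e^{-t}$ respectively. Put $t_n=\log q_n$ and
$$\ga_n=\begin{pmatrix}q_n&-p_n\\(-1)^{n-1}q_{n-1}&(-1)^np_{n-1}\end{pmatrix}\in\SL_2(\ZZ)\;.$$
Both $|q_n\xi-p_n|$ and $|q_{n-1}\xi-p_{n-1}|$ are at most $1/q_n$, so that $\ga_na_{t_n}$ is bounded.

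(3) Let $G=T_v=\mathbb G_m^r$. Every sequence of distinct points $\ga_n$ with $S$-unit coordinates has a tracking subsequence, with $a_n=\ga_n^{-1}$ and $t_n$ the logarithmic height of $\ga_n$.

\medskip
In this section and the next one, we fix a tracking sequence with direction $Y$. For a representation $W$ and $v\in S$, write
$$W\otimes k_v=\bigoplus_{\lambda\in\RR}W_{v,\lambda}\;,$$
where $W_{v,\lambda}$ is the sum of the eigenspaces of $T_v$ whose characters satisfy $Y_v(\chi)=-\lambda$. Its elements are {\it homogeneous of weight $\lambda$}, and $a_n^{-1}$ multiplies their norms by $e^{\lambda t_n+o(t_n)}$. These spaces are the eigenspaces of the subtorus $T_v^Y$, the common kernel of the characters with $Y_v(\chi)=0$. In Example (1), we have $T^Y=T$.

For $w\neq0$ in $W\otimes k_v$, let $e_v(w)$ be the largest weight of a non zero component of $w$, and let $w^+$ be this component. Then
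\begin{equation}\label{growth}
\log\|a_n^{-1}w\|_v=e_v(w)\,t_n+o(t_n)\;.
\end{equation}
For $w\neq0$ in $W$, put $e(w)=\sum_{v\in S}e_v(w)$, so that $e(w\otimes w')=e(w)+e(w')$. For a subspace $V\subset W$ of dimension $m\geq1$, let $e(V)$ be the value of $e$ on the line $\bigwedge^mV$. A basis of $V\otimes k_v$ is {\it reduced} if the top components of its vectors are linearly independent. Any basis adapted to the filtration by the subspaces $\{e_v\leq\lambda\}$ is reduced. Given reduced bases $(x_{v,i})_i$ for all $v\in S$, we have
\begin{equation}\label{sumweights}
e(V)=\sum_{v,i}e_v(x_{v,i})\;.
\end{equation}

\begin{lemm}\label{semistable}
For every representation $W$ and every $w\neq0$ in $W$, we have $e(w)\geq0$.
\end{lemm}

\begin{proof}
The non zero vectors $\ga_nw=(\ga_na_n)a_n^{-1}w$ lie in a lattice. Hence $\prod_v\|\ga_nw\|_v$ is bounded away from $0$. By \eqref{growth}, it is at most $e^{e(w)t_n+o(t_n)}$.
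\end{proof}

A vector or subspace of a representation is {\it neutral} if $e$ vanishes on it. Let $H_1$ be the intersection of the stabilizers of all the neutral lines, in all representations. By Noetherianity, finitely many lines suffice. Taking their tensor product, we find one neutral vector $w_0$, in a representation $W_0$, such that $H_1$ is the stabilizer of the line through $w_0$. The {\it envelope} $H$ is the identity component of $H_1$. It is a $\QQ$-subgroup, it depends only on the flat and the direction, and it preserves every neutral subspace. This is a concrete version of the Tannakian groups of semistable filtered spaces arising from \cite{FW}; compare \cite{Fuj}.

Let $U_v$ be the unipotent group with Lie algebra $\bigoplus_{\lambda<0}\mathfrak g_{v,\lambda}$. For $u\in U_v(\QQ_v)$, the operator $u-1$ strictly lowers weights in every representation. Hence $u$ preserves $e_v$, and $a_n^{-1}ua_n$ tends to $1$ exponentially fast in $t_n$.

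\begin{prop}\label{envelope}
(1) For every $v\in S$, there exists $u_v\in U_v(k_v)$ such that $u_vT_v^Yu_v^{-1}\subset H$.

(2) Assume that $Y_v=0$ for $v\neq\infty$. Then $H_1$ fixes every neutral vector, and $H$ has no non trivial $\QQ$-character. Every connected $\QQ$-subgroup without non trivial $\QQ$-character which contains a $U_\infty(\RR)$-conjugate of $T_\infty^Y$ contains $H$.
\end{prop}

\begin{proof}
(1) Let $O$ be the orbit of $w_0$ under $G\times\mathbb G_m$, where $\mathbb G_m$ acts by scalars. Let $\overline O$ be its Zariski closure and $B=\overline O-O$. Then $B$ is a closed $G$-invariant cone defined over $\QQ$. Fix $v$, and let $\lambda=e_v(w_0)$.

Consider $w\in O(k_v)$ with $w^+=w_0^+$. Write $w=w^++w'+w''$, where $w'$ has weight $\mu<\lambda$ and the components of $w''$ have weights less than $\mu$. We claim that $w^+\in\overline O$, and that $w'$ is Zariski tangent to $\overline O$ at $w^+$. The ideal of $\overline O$ over $k_v$ is spanned by forms $F$ that are eigenvectors of $T_v$. Let $m$ be the degree of such a form, and expand $F(w)$ multilinearly in the homogeneous components of $w$. There is a number $\nu$ such that a term vanishes unless the weights of its $m$ arguments add up to $\nu$. The terms with total weights $m\lambda$ and $(m-1)\lambda+\mu$ add up to $F(w^+)$ and $dF_{w^+}(w')$ respectively. Each of these two numbers is therefore $0$ or $F(w)$, and $F(w)=0$. This proves the claim.

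Let us show that $w_0^+\notin B$, by a device of Kempf \cite{Kem}. Choose $m\geq1$ such that the space $I$ of rational forms of degree $m$ vanishing on $B$ contains a form not vanishing at $w_0$. The evaluation map $\phi:W_0\to I^*$ is equivariant and homogeneous of degree $m$, and $\phi(w_0)\neq0$. Thus $e_{v'}(\phi(w_0))\leq m\,e_{v'}(w_0)$ for all $v'\in S$. At $v$, the component of weight $m\lambda$ of $\phi(w_0)$ is $\phi(w_0^+)$. If $w_0^+$ were in $B$, the inequality at $v$ would be strict, giving $e(\phi(w_0))<0$. This is excluded by Lemma \ref{semistable}.

So $w_0^+$ lies in the open orbit $O$ of $\overline O$. As the characteristic is zero, the tangent space there is $(\mathfrak g\otimes k_v)w_0^++k_vw_0^+$. With $w$ as above, it follows that $w'=\zeta w_0^+$ for some $\zeta\in\mathfrak g_{v,\mu-\lambda}$. Then $\exp(-\zeta)w$ has top component $w_0^+$, and its other components have weights less than $\mu$. There are finitely many weights. Starting from $w_0$ and iterating, we obtain $u_v\in U_v(k_v)$ with $w_0=u_vw_0^+$. The connected group $u_vT_v^Yu_v^{-1}$ stabilizes the line through $w_0$, hence lies in $H$.

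(2) Here $e=e_\infty$. If $w\in W$ is neutral, so is $(w,1)\in W\oplus\QQ$. Hence $H_1$ fixes $w$. In particular $G/H_1$ is the orbit of $w_0$, so that it is quasi-affine, and so is its finite cover $G/H$. By \cite{BHM}, this implies that for every character $\chi$ of $H$ there is a non zero regular function $f_\chi$ on $G$ with $f_\chi(gh)=\chi(h)f_\chi(g)$ for $h\in H$. If $\chi$ is defined over $\QQ$, these are rational linear conditions, and we may take $f_\chi$ rational. Regard it as a vector for the action by right translations. By (1), the vectors $u_\infty^{-1}f_\chi$ and $u_\infty^{-1}f_{\chi^{-1}}$ are homogeneous, with opposite weights. By Lemma \ref{semistable}, both weights are zero. So $f_\chi$ is neutral, it is fixed by $H$, and $\chi=1$.

Finally, let $H'$ be a subgroup as in the last assertion. By Chevalley's theorem, it is the stabilizer of a rational line. It fixes a generator $w$ of this line. Some $U_\infty(\RR)$-translate of $w$ has weight $0$, so that $w$ is neutral and $H\subset H'$.
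\end{proof}

The tracking sequence is {\it adapted} if $T_v^Y\subset H$ for every $v$. This can always be arranged, by conjugating the tori, the direction and the $a_n$ by $u=(u_v)$. Indeed,
$$\ga_n\,ua_nu^{-1}=(\ga_na_n)(a_n^{-1}ua_n)u^{-1}$$
is subexponential, and $\ga_n$, $t_n$, the functions $e_v$ and the group $H$ are unchanged.

\section{A group-theoretic form of the Subspace Theorem}\label{sec:sub}

We use the Subspace Theorem of Schmidt and Schlickewei in the following form (see \cite[Chap.~7]{BG}).

\begin{theo}\label{ST}
Let $m\geq2$ and $\epsilon>0$. For $v\in S$, let $L_{v,1},\dots,L_{v,m}$ be linearly independent linear forms in $m$ variables with coefficients in $k_v$. The non zero $x\in\ZZ_S^m$ such that
$$\prod_{v\in S}\prod_{i=1}^m|L_{v,i}(x)|_v\leq\Big(\prod_{v\in S}\|x\|_v\Big)^{-\epsilon}$$
lie in finitely many proper subspaces of $\QQ^m$.
\end{theo}

A sequence in a non zero finite dimensional $\QQ$-vector space $V$ is {\it generic in $V$} if no proper subspace contains a subsequence of it. Every sequence of non zero vectors has a subsequence which is generic in some subspace: take a minimal subspace containing a subsequence.

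\begin{lemm}\label{product}
Let $(w_n)$ be generic in $V$ and contained in a lattice, with $\|w_n\|_v\leq e^{O(t_n)}$ for $v\in S$. If $(L_{v,i})_i$ is a basis of $V^*\otimes k_v$ for every $v\in S$, then
$$\liminf_{n\to+\infty}\;\frac1{t_n}\sum_{v,i}\log|L_{v,i}(w_n)|_v\;\geq\;0\;.$$
\end{lemm}

\begin{proof}
If $\dim V=1$, this is the product formula. Otherwise, choose coordinates in which the $w_n$ are $S$-integral. If the lower limit were negative, a subsequence would satisfy the inequality of Theorem \ref{ST} for some $\epsilon>0$, contrary to genericity.
\end{proof}

In the rest of this section, the tracking sequence is adapted. For a representation $W$, a non zero $L\in W^*\otimes k_v$ and $w\in W$, we have $L(w)=(a_n^{-1}L)(a_n^{-1}w)$. Hence
\begin{equation}\label{upper}
|L(w)|_v\leq e^{e_v(L)t_n+o(t_n)}\,\|a_n^{-1}w\|_v\;,
\end{equation}
uniformly in $w$. The next result is the key step.

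\begin{prop}\label{key}
Let $(w_n)$ be a sequence in a lattice of a representation $W$, generic in a subspace $V$, such that $(a_n^{-1}w_n)$ is subexponential.
\begin{enumerate}
\item[(1)] The subspace $V$ is neutral, hence invariant under $H$.
\item[(2)] If $v\in S$, and $L\in W^*\otimes k_v$ is homogeneous of weight $\lambda$ and does not vanish on $V$, then $\log|L(w_n)|_v=\lambda t_n+o(t_n)$.
\end{enumerate}
\end{prop}

\begin{proof}
The norms of the $w_n$ are at most $e^{O(t_n)}$, so that Lemma \ref{product} applies.

(1) For each $v$, let $(x_{v,i})_i$ be a reduced basis of $V\otimes k_v$, with dual basis $(L_{v,i})_i$. Complete $(x_{v,i}^+)_i$ to a homogeneous basis of $W\otimes k_v$. Let $\sigma$ be the linear map which sends $x_{v,i}^+$ to $x_{v,i}$ and fixes the other basis vectors. Both $\sigma-1$ and $\sigma^{-1}-1$ strictly lower weights, so that $a_n^{-1}\sigma^{-1}a_n$ tends to $1$. Therefore
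$$a_n^{-1}\sum_iL_{v,i}(w_n)\,x_{v,i}^+=(a_n^{-1}\sigma^{-1}a_n)\,a_n^{-1}w_n$$
has norm at most $e^{o(t_n)}$. Looking at each weight separately, we get
$$|L_{v,i}(w_n)|_v\leq e^{-e_v(x_{v,i})t_n+o(t_n)}\;.$$
By \eqref{sumweights} and Lemma \ref{product}, we have $e(V)\leq0$. By Lemma \ref{semistable}, we have $e(V)=0$.

(2) For every $v'\in S$, the space $V\otimes k_{v'}$ is invariant under $T_{v'}^Y\subset H$, hence is graded. So its dual has a basis consisting of restrictions of homogeneous forms. At the place $v$, we choose such a basis containing the restriction of $L$. The weights of all these forms add up to $-e(V)=0$. Each form satisfies the upper bound \eqref{upper}. If $|L(w_n)|_v\leq e^{(\lambda-\epsilon)t_n}$ held along a subsequence, for some $\epsilon>0$, then the product over all the forms would be at most $e^{-\epsilon t_n+o(t_n)}$ there. This contradicts Lemma \ref{product}.
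\end{proof}

The algebra $\QQ[G]$ of regular functions is a union of representations, for the action $(gf)(x)=f(xg)$. So the elements of $k_v[G]$ have homogeneous components. A sequence $(f_n)$ in $k_v[G]$ is {\it slow} if
$$f_n=\sum_{j=1}^mc_{n,j}\,\varphi_j\;,$$
with fixed $\varphi_j\in k_v[G]$ and subexponential integers $c_{n,j}$. Constant sequences are slow. The general case plays the part of the moving targets of \cite{RV}. Here is our main result.

\begin{theo}\label{main}
Let $(\ga_n,a_n,t_n)$ be an adapted tracking sequence with envelope $H$, and let $v\in S$. Let $(f_n)$ be a slow sequence in $k_v[G]$ such that no $f_n$ vanishes identically on $\ga_nH$. Let $\lambda_n$ be the largest weight of a homogeneous component of $f_n$ which does not vanish identically on $\ga_nH$. Then $f_n(\ga_n)\neq0$ for $n$ large enough, and
$$\log|f_n(\ga_n)|_v=\lambda_nt_n+o(t_n)\;.$$
In particular, if $H=G$, then $\log|f(\ga_n)|_v=e_v(f)\,t_n+o(t_n)$ for every non zero $f\in k_v[G]$.
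\end{theo}

\begin{proof}
It suffices to show that every subsequence has a further subsequence along which the conclusion holds. The homogeneous components of $(f_n)$ are finitely many slow sequences. We may assume that the set of weights whose component vanishes on $\ga_nH$ does not depend on $n$. These components vanish at $\ga_n$. If the theorem holds for each of the other components, then the one of largest weight dominates. We may therefore assume that all the $\varphi_j$ are homogeneous of the same weight $\lambda$.

Let $E\subset\QQ[G]$ be a representation such that $\varphi_j\in E\otimes k_v$ for all $j$. Let $\ev_g\in E^*$ be the evaluation at $g$, so that $h^{-1}\ev_g=\ev_{gh}$. In $W=(E^*)^m$, define
$$w_n=(c_{n,j}\ev_{\ga_n})_{1\leq j\leq m}\qquad\text{and}\qquad L(\ell_1,\dots,\ell_m)=\sum_j\ell_j(\varphi_j)\;.$$
The $w_n$ lie in a lattice, and $a_n^{-1}w_n=(c_{n,j}\ev_{\ga_na_n})_j$ is subexponential. The form $L$ has weight $\lambda$, and
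$$L(h^{-1}w_n)=f_n(\ga_nh)\qquad\text{for $h\in H$}\;.$$
By hypothesis, this is not identically zero in $h$. In particular $w_n\neq0$, and we may assume that $(w_n)$ is generic in a subspace $V$. By Proposition \ref{key} (1), the space $V$ is $H$-invariant, so that $L$ does not vanish on $V$. Since $L(w_n)=f_n(\ga_n)$, Proposition \ref{key} (2) concludes the proof.
\end{proof}

Once Zariski density is known, the dimension count used for tori in \cite{CZ,Lev} gives a gcd bound.

\begin{theo}\label{gcd}
Assume that $H=G$. Let $f,g\in\QQ[G]$ take values in $\ZZ_S$ on $\Ga$, and assume that their common zeros have codimension at least $2$ in $G$. For $n$ large enough, let $d_n$ be the positive integer, prime to the primes in $S$, which generates the ideal $(f(\ga_n),g(\ga_n))$ of $\ZZ_S$. Then $\log d_n=o(t_n)$.
\end{theo}

\begin{proof}
We may assume that $r=\dim G\geq1$. Let $E_D\subset\QQ[G]$ be the representation formed by the polynomials of degree at most $D$ in the matrix entries. Let $V_D$ be its intersection with the ideal $(f,g)$. By the theory of Hilbert polynomials, $\dim E_D\asymp D^r$ and $\dim(E_D/V_D)=O(D^{r-2})$. Hence $\dim V_D\asymp D^r$ for large $D$.

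The weights of $E_D$ are $O(D)$ in absolute value. Their sum over all places is $e(E_D)$, and this is $0$ by Lemma \ref{semistable} applied to the top exterior powers of $E_D$ and $E_D^*$. Let $(\varphi_{v,i})_i$ be a reduced basis of $V_D\otimes k_v$. The numbers $e_v(\varphi_{v,i})$ are the weights of $E_D$ at $v$, counted with multiplicity, with $O(D^{r-2})$ of them removed. Thus
$$\sum_{v,i}e_v(\varphi_{v,i})\leq c\,D^{r-1}\;,$$
with $c$ independent of $D$.

Let $w_n\in V_D^*$ be the restriction of $d_n^{-1}\ev_{\ga_n}$. Each element of a basis of $V_D$ is of the form $f'f+g'g$ with $f',g'\in\QQ[G]$, so that the $w_n$ lie in a lattice. Their norms are at most $e^{O(t_n)}$. The sequence is generic in $V_D^*$, since by Theorem \ref{main} a non zero element of $V_D$ vanishes at $\ga_n$ for finitely many $n$ only. By \eqref{upper}, and as $\prod_{v\in S}|d_n|_v=d_n$,
$$\sum_{v,i}\log|w_n(\varphi_{v,i})|_v\leq c\,D^{r-1}t_n-(\dim V_D)\log d_n+o(t_n)\;.$$
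Lemma \ref{product} gives $\limsup_n(\log d_n)/t_n\leq c\,D^{r-1}/\dim V_D$, which tends to $0$ as $D\to+\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ML}]
Take $S=\{\infty\}$. Replacing $a_t$ by $xa_tx^{-1}$ and $\Omega$ by $\Omega x^{-1}$, we may assume that $x=1$. As $\Ga$ is discrete, every sequence of distinct elements of $R$ gives a tracking sequence as in Example (1). They all have the same envelope $H$. Since $w_0$ is neutral, $a_{-t}w_0$ is bounded for $t\geq0$. So $Rw_0$ is a bounded subset of a lattice, and is finite. Hence $R$ lies in finitely many cosets of $H_1$, and therefore of $H$.

If an infinite subset of $R\cap\ga H$ were not Zariski dense in $\ga H$, some $f\in\QQ[G]$ would vanish on it but not on $\ga H$. After adapting the tracking sequence, this contradicts Theorem \ref{main}.
\end{proof}

\section{Shrinking targets and spiraling geodesics}\label{sec:spiral}

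In this section $S=\{\infty\}$, and we omit the index $v$. Tracking sequences are not assumed to be adapted, and $u\in U(k)$ is given by Proposition \ref{envelope} (1).

\begin{prop}\label{approach}
Let $(\ga_n,a_n,t_n)$ be a tracking sequence with $\ga_na_n$ bounded. Let $Z$ be an algebraic target, invariant on the right under a Zariski dense subgroup of $T(\RR)$. Assume that $d(\ga_na_n,Z)=O(e^{-\epsilon t_n})$ for some $\epsilon>0$. Then $\ga_nH(\RR)u\subset Z$ for $n$ large enough. If $Z$ is also invariant on the right under $U(\RR)$, then $\ga_n\in Z$ for $n$ large enough.
\end{prop}

\begin{proof}
The ideal of $Z$ in $k[G]$ is invariant under $T$. So $Z$ is the common zero set of finitely many $F\in k[G]$, each satisfying $F(ga)=\chi(a)F(g)$ for $a\in T$ and some character $\chi$. Fix such an $F$, and let $\lambda=-Y(\chi)$ be its weight.

The elements $\ga_nua_n=(\ga_na_n)(a_n^{-1}ua_n)$ are bounded, and lie at distance $O(e^{-\epsilon't_n})$ from $Z$, for some $\epsilon'>0$. As $F$ is Lipschitz on bounded sets,
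$$|F(\ga_nu)|=|\chi(a_n)|^{-1}\,|F(\ga_nua_n)|\leq e^{(\lambda-\epsilon')t_n+o(t_n)}\;.$$
The function $g\mapsto F(gu)$ belongs to $k[G]$, and is homogeneous of weight $\lambda$ for the adapted tracking sequence $(\ga_n,ua_nu^{-1},t_n)$. By Theorem \ref{main}, it vanishes identically on $\ga_nH$ for all but finitely many $n$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{targets}]
Assume that (1) fails. Proposition \ref{approach} then applies to the algebraic flow $b_t=xa_tx^{-1}$ and the target $Zx^{-1}$. It gives $\ga\in\Ga$ with $\ga H(\RR)ux\subset Z$. Put $H'=\ga H\ga^{-1}$ and $y=\ga ux$, so that $H'(\RR)y\subset Z$. By Proposition \ref{envelope}, the group $H'$ has no non trivial $\QQ$-character, and it contains $ya_ty^{-1}=\ga ub_tu^{-1}\ga^{-1}$. Finally,
$$\Ga ya_t=\Ga xa_t\,(x^{-1}b_{-t}ub_tx)\;,$$
and the last factor tends to $1$.
\end{proof}

We return to the compact manifold $M=\Ga\backslash X$ of the introduction, and collect three facts.

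(a) Let $\xi\in\partial_\infty X$ be algebraic. Choose an algebraic point $\xi_-\neq\xi$, for instance in $\Ga\xi$, and let $\ell$ be a geodesic line from $\xi_-$ to $\xi$. Let $a_t=\exp(tY)$ be the group of transvections along $\ell$, with $Y$ in the non compact simple factor of $\mathfrak g\otimes\RR$, so that $a_t\ell(0)=\ell(t)$. The intersection of the stabilizer algebras of $\xi$ and $\xi_-$ is the Lie algebra of a Levi subgroup defined over $k$, and $\RR Y$ is the Lie algebra of the maximal $\RR$-split torus in its center. Since $k$ is real closed, this torus is defined and split over $k$. Hence $(a_t)$ is an algebraic flow. Both $(a_t)$ and $U(\RR)$ fix $\xi$. A sequence $\ga_na_{t_n}$ is bounded if and only if $\ga_n\ell(t_n)$ is.

(b) By means of the stabilizer algebras, we regard $\partial_\infty X$ as a compact submanifold of a Grassmannian of $\mathfrak g\otimes\RR$, with the induced distance. Its algebraic points are its $k$-points. A maximal compact subgroup acts transitively on it, so that two points at distance $\eta$ differ by a group element at distance $O(\eta)$ from $1$.

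(c) If two geodesic rays start in a fixed compact subset of $X$, and stay within a fixed distance of each other for a time $\tau$, then their points at infinity are at distance $O(e^{-\tau})$. This follows by comparing angles at a base point with those in curvature $-1$.

\begin{proof}[Proof of Theorem \ref{spiral}]
Let $\widetilde C$ be a component of the preimage of $C$ in $X$, and $\Sigma=\partial_\infty\widetilde C$. The set $\Sigma$ is a pair of points or an orbit of a compact subgroup of $G(\RR)$. So it is a real algebraic subset of the Grassmannian. Since $C$ is compact, the fixed points of the non trivial elements of $\Ga$ preserving $\widetilde C$ are dense in $\Sigma$. These points are algebraic, as their stabilizer algebras are sums of generalized eigenspaces of rational matrices. Hence $\Sigma$ is defined over $k$.

Let $\xi$ be the point at infinity of a lift of $\rho$, with $\ell$ and $(a_t)$ as in (a). Then $Z=\{g\in G(\RR):g\xi\in\Sigma\}$ is an algebraic target, invariant on the right under $(a_t)$ and $U(\RR)$.

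Assume that $\mathfrak p(\rho,t)/t$ does not tend to $0$. There are then $\epsilon>0$ and $t_n\to+\infty$ such that $\rho([t_n,(1+\epsilon)t_n])$ lies in the tubular neighborhood of $C$. Since $C$ is compact, there are $\ga_n\in\Ga$ such that $\ga_n\ell(t_n)$ is bounded and $\ga_n\ell([t_n,(1+\epsilon)t_n])$ stays at bounded distance from $\widetilde C$. Project the endpoints of this segment to $\widetilde C$, and extend the segment joining the projections to a ray in $\widetilde C$. By (c), we get $d(\ga_n\xi,\Sigma)=O(e^{-\epsilon t_n})$. By (b), we get $d(\ga_na_{t_n},Z)=O(e^{-\epsilon t_n})$. Proposition \ref{approach} gives $\ga_n\xi\in\Sigma$ for some $n$. Thus $\rho$ is asymptotic to a ray in $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fellow}]
Let $\ell,a_t$ and $\ell',a'_t$ be associated with $\xi$ and $\xi'$ as in (a). After enlarging $r$, we may replace $\rho,\rho'$ by $\ell,\ell'$. Suppose that there are counterexamples $(s_n,t_n,\delta_n)$ with $t_n\to+\infty$. We may assume that $s_n/t_n$ converges.

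Choose $\ga_n\in\Ga$ with $\ga_n\ell(t_n)$ bounded, and put $\ga'_n=\ga_n\delta_n$. Then $\ga'_n\ell'(s_n)$ is bounded too. So $\big((\ga'_n,\ga_n),(a'_{s_n},a_{t_n}),t_n\big)$ is a tracking sequence in $G\times G$, for the product of the two tori. Its unipotent group is contained in the product of those of the two flows. The algebraic target
$$Z=\{(g',g)\in G(\RR)\times G(\RR)\;:\;g'\xi'=g\xi\}$$
is invariant under this group and under all the $(a'_s,a_t)$. By (c) and (b), its distance to $(\ga'_na'_{s_n},\ga_na_{t_n})$ is $O(e^{-\epsilon t_n})$. Proposition \ref{approach} gives $\ga'_n\xi'=\ga_n\xi$, that is $\delta_n\xi'=\xi$, for large $n$. This is a contradiction.
\end{proof}

The pigeonhole argument of \cite{AB,Bug} turns this into a transcendence statement.

\begin{coro}
Consider an infinite geodesic word in a finite generating set of $\Ga$, with limit point $\xi\in\partial_\infty X$, and let $c(n)$ be the number of its distinct subwords of length $n$. If $\xi$ is algebraic and is fixed by no non trivial element of $\Ga$, then $c(n)/n$ tends to $+\infty$.
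\end{coro}

\begin{proof}
Let $\omega_i\in\Ga$ be the prefix of length $i$, and $o\in X$. The points $\omega_io$ form a quasi-geodesic, at bounded distance from a ray $\rho$ ending at $\xi$. Suppose that $c(n)\leq\kappa n$ for infinitely many $n$. For such $n$, the same subword of length $n$ follows two prefixes $\omega_i,\omega_j$, with $i<j\leq\kappa n$. The element $\delta=\omega_j\omega_i^{-1}\neq1$ sends $\omega_{i+l}o$ to $\omega_{j+l}o$ for $0\leq l\leq n$. So $\delta\rho(s+\tau)$ and $\rho(t+\tau)$ stay at bounded distance for $0\leq\tau\leq\kappa'n$, with $s,t=O(n)$ and $\kappa'>0$ fixed. Keeping the second half of this interval, we have $t\to+\infty$. Replacing $\delta$ by its inverse if needed, we have $s\leq t$. Theorem \ref{fellow} gives $\delta\xi=\xi$ for large $n$, a contradiction.
\end{proof}

\section{Diophantine approximation of algebraic numbers}

\begin{proof}[Proof of Theorem \ref{CF}]
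We use the tracking sequence of Example (2). For $n$ of fixed parity, a linear change of variables identifies $\mathcal Q$ with $\SL_2$ and $z_n$ with $\ga_n$. The group $U$ fixes the vector $(\xi,1)$. By Proposition \ref{envelope}, the envelope is a connected $\QQ$-subgroup of $\SL_2$ without non trivial $\QQ$-character, containing a one-dimensional torus with eigenvector $(\xi,1)$.

Any such subgroup is $\SL_2$. Otherwise it would be a torus or a Borel subgroup defined over $\QQ$. The two eigenlines of such a torus are permuted by the Galois group, which would force $\deg\xi\leq2$. Such a Borel subgroup has a non trivial $\QQ$-character, the determinant of its adjoint action.

(1) The weights are integers. By Theorem \ref{main}, we have $|P(z_n)|=q_n^{\lambda+o(1)}$ with $\lambda=e(P)\geq0$. If $\lambda=0$, then $P$ is neutral. It is then fixed by $H=\SL_2$, hence constant, which is excluded. For a prime $p$, take $S=\{\infty,p\}$, $\Ga=\SL_2(\ZZ_S)$ and $T_p$ trivial. The envelope is unchanged, and all the weights at $p$ are zero. Theorem \ref{main} gives $|P(z_n)|_p=q_n^{o(1)}$.

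(2) This is Theorem \ref{gcd} with $S=\{\infty\}$.

(3) Suppose that $\gcd(q_m,q_n)\geq q_n^\epsilon$ along a sequence of pairs $m<n$ with $n\to+\infty$, where $\epsilon>0$. We may assume that $\log q_m/\log q_n$ tends to some $\theta\in[\epsilon,1]$. The gcd divides the non zero integer $p_nq_m-p_mq_n$, and
$$|p_nq_m-p_mq_n|\leq q_m|q_n\xi-p_n|+q_n|q_m\xi-p_m|\leq2q_n/q_m\;.$$
Hence $\theta<1$.

The pairs $(\ga_m,\ga_n)$ give a tracking sequence in $\SL_2\times\SL_2$. As $\theta>0$, both projections of its envelope $H$ are subgroups of the kind considered above, hence equal $\SL_2$. By Goursat's lemma, the Lie algebra of $H$ is either $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ or the graph of an automorphism of $\mathfrak{sl}_2$. By Proposition \ref{envelope} (1), it contains over $\RR$ an element $(\theta Y_1,Y_2)$, where $Y_1$ and $Y_2$ have eigenvalues $\pm1$. Automorphisms preserve the Killing form, so a graph would force $\theta=1$. Thus $H=\SL_2\times\SL_2$. Theorem \ref{gcd}, applied to the upper left entries of the two factors, gives a contradiction.
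\end{proof}

\begin{proof}[Proof of Theorem \ref{simult}]
Let $\widehat F$ be the homogenization of $F$, and $\widehat\alpha=(1,\alpha)$. If the theorem fails, there are $w_n=(q_n,p_n)\in\ZZ\times\ZZ^d$ with $q_n\to+\infty$, such that
$$\widehat F(w_n)=0\qquad\text{and}\qquad\|p_n-q_n\alpha\|_\infty\leq q_n^{-1/d+o(1)}\;.$$
Let $a_t\in\SL_{d+1}(\RR)$ multiply $\widehat\alpha$ by $e^{dt}$, and the vectors of $\{0\}\times\RR^d$ by $e^{-t}$. With $t_n=\frac1d\log q_n$, the sequence $(a_{-t_n}w_n)$ is subexponential.

Schmidt's theorem on simultaneous approximation \cite[Chap.~VI]{Sch} says that, for every $\epsilon>0$, the inequality $\|p-q\alpha\|_\infty<|q|^{-1/d-\epsilon}$ has finitely many integer solutions with $q\neq0$. So the shortest non zero vector of the unimodular lattice $a_{-t}\ZZ^{d+1}$ has length $e^{o(t)}$. By Minkowski's second theorem, this lattice has a basis of vectors of length $e^{o(t)}$. We thus obtain $\ga_n\in\SL_{d+1}(\ZZ)$ such that $(\ga_n,a_{t_n},t_n)$ is a tracking sequence. Let $H$ be its envelope.

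The integer vectors $\ga_nw_n$ are subexponential. Hence the functions $f_n:g\mapsto\widehat F(g^{-1}\ga_nw_n)$ form a slow sequence, and $f_n(\ga_n)=0$. By Theorem \ref{main}, the function $f_n$ vanishes on $\ga_nH$ for large $n$. So $\widehat F$ vanishes on the Zariski closure $\mathcal C_n$ of $\CC^*H(\CC)w_n$. This is an irreducible $H$-invariant cone, defined over $\QQ$.

The group $H$ contains the elements $ua_tu^{-1}$, and $u$ fixes $\widehat\alpha$, which has the lowest weight. These elements multiply $\widehat\alpha$ by $e^{dt}$, and a complementary hyperplane $\Pi$ by $e^{-t}$. If $z=c\,\widehat\alpha+z'$ lies in $\mathcal C_n$, with $c\neq0$ and $z'\in\Pi$, then so does $c\,e^{(d+1)t}\widehat\alpha+z'$ for every $t$. Hence $z+\CC\widehat\alpha\subset\mathcal C_n$. Since $w_n/q_n$ tends to $\widehat\alpha$, we have $w_n\notin\Pi$ for large $n$, and such points $z$ are then dense in $\mathcal C_n$. So $\mathcal C_n$ is invariant under translation by $\CC\widehat\alpha$. Being defined over $\QQ$, it is invariant under translation by the Galois conjugates of this line as well. These span $\CC^{d+1}$, by the linear independence hypothesis. Hence $\mathcal C_n=\CC^{d+1}$ and $F=0$, a contradiction.
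\end{proof}

\section{Approximating algebraic points}

The set of geodesics through a point is not invariant under $U(\RR)$. We therefore use the whole coset given by Proposition \ref{approach}.

\begin{proof}[Proof of Theorem \ref{points}]
Let $\widetilde x_0$ and $\widetilde\rho$ be lifts of $x_0$ and $\rho$. Take $\ell$ and $a_t=\exp(tY)$ as in fact (a) of Section \ref{sec:spiral}, with $\ell$ parametrized so that $d(\widetilde\rho(t),\ell(t))=O(e^{-t})$. Let $\mathfrak k$ be the stabilizer algebra of $\widetilde x_0$, and $\mathfrak s$ its orthogonal for the Killing form. Both are defined over $k$. We have $[\mathfrak s,\mathfrak s]\subset\mathfrak k$, and the abelian subspaces of $\mathfrak s$ have dimension at most $1$, since $X$ has rank one. The set
$$Z=\{g\in G(\RR)\;:\;\Ad(g)Y\in\mathfrak s\}$$
is an algebraic target, invariant under the flow. An element $g$ of $G(\RR)^\circ$ belongs to $Z$ if and only if the line $g\ell$ passes through $\widetilde x_0$.

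Assume that $d(\rho(t_n),x_0)<e^{-\epsilon t_n}$, with $0<\epsilon\leq1$ and $t_n\to+\infty$. There are $\ga_n\in\Ga$ such that $d(\ga_n\ell(t_n),\widetilde x_0)=O(e^{-\epsilon t_n})$. So $\ga_na_{t_n}$ is bounded. Multiplying it on the left by the transvection from $\ga_n\ell(t_n)$ to $\widetilde x_0$, we see that its distance to $Z$ is $O(e^{-\epsilon t_n})$. By Theorem \ref{ML} and Proposition \ref{approach}, after extraction, the $\ga_n$ are distinct and lie in a single coset $\ga H$, with $\ga\in\Ga$ and $\ga H(\RR)u\subset Z$.

The element $Y'=\Ad(u)Y$ lies in the Lie algebra of $H(\RR)$. The span $\mathfrak a$ of $\Ad(H(\RR))Y'$ is an ideal of this Lie algebra, and it is contained in $\Ad(\ga^{-1})\mathfrak s$. Therefore
$$[\mathfrak a,\mathfrak a]\subset\Ad(\ga^{-1})(\mathfrak s\cap\mathfrak k)=0\;,$$
and $\mathfrak a=\RR Y'$. The infinitely many elements $\ga^{-1}\ga_n$ of $\Ga$ thus preserve $\RR Y'$, hence preserve the geodesic line $u\ell$. As $\Ga$ acts properly on $X$, this line projects to a closed geodesic of $M$. That geodesic passes through $x_0$, because $\ga u\in Z$. The ray $\rho$ is asymptotic to it, because $u$ fixes the point at infinity of $\widetilde\rho$.
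\end{proof}

\end{document}
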